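\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\spc}{\mathrm{sp}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[Are quadratic $L$-functions 1-RSB spin glasses?]{Are quadratic $L$-functions over function fields\\ 1-RSB spin glasses?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arguin and Tai conjectured that, at low temperature, the Gibbs measure of the Riemann zeta function on a short interval has the overlap distribution of a spin glass with one step of replica symmetry breaking (1-RSB). We prove the analogous statement for quadratic $L$-functions over $\F_q(t)$. The result is unconditional, holds on the critical line, and requires only that $q$ and the genus $g$ tend to infinity, at unrelated speeds. The Gibbs weights are Poisson--Dirichlet with parameter $2/\beta$. We also show that the maximum of $\log|L|$ on an interval is $\log g-\frac34\log\log g+O(1)$ and that, once centred at its median, it converges in law to a randomly shifted Gumbel variable, as predicted by Fyodorov, Hiary and Keating.
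\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Background}
Let $\tau$ be uniform on $[T,2T]$. Fyodorov, Hiary \& Keating \cite{FHK,FK} predicted that
\begin{equation}\label{eq:FHK}
\max_{h\in[0,1]}\log|\zeta(\tfrac12+\ii\tau+\ii h)|-\log\log T+\tfrac34\log\log\log T
\end{equation}
converges in law. They regard $-\log|\zeta|$ as the energy of a log-correlated disordered system that freezes at inverse temperature $\beta=2$. The leading order of the maximum was found in \cite{Naj,ABBRS}, and the free energy in \cite{AOR}. After work of Harper \cite{Har}, Arguin, Bourgade \& Radziwi\l\l\ \cite{ABR1,ABR2} proved that \eqref{eq:FHK} is tight.

Arguin \& Tai \cite{AT} asked about the structure of the frozen phase. They conjectured that for $\beta>2$ two points sampled from $|\zeta|^\beta\rd h$ have overlap $0$ with probability $2/\beta$, and overlap $1$ otherwise. They proved this for a random Euler product, whose Gibbs weights were then shown to be Poisson--Dirichlet by Ouimet \cite{O1}.

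Both conjectures concern the heights of the peaks to precision $o(1)$. At this precision the positions of individual zeros matter, and the known moments of $\zeta$ do not determine them. Limit laws have been obtained where this difficulty is absent or where there is an explicit model. This is the case for Gaussian fields \cite{BDZ,MRV}, for the circular ensembles \cite{PZ,LNPZ}, and for $\zeta$ on expanding intervals to the right of the critical line \cite{O2,O3}. We know of no such law on the critical line for a family of $L$-functions whose conductor tends to infinity first.

Over function fields, the theorem of Katz \& Sarnak \cite{KS} reduces these questions to random matrices if $q\to\infty$ before the genus $g$ does. The arithmetic lies in the opposite order of limits, which is the one in the work of Ellenberg, Venkatesh \& Westerland \cite{EVW} on the Cohen--Lenstra heuristics. In that order, Bergstr\"om, Diaconu, Petersen \& Westerland \cite{BDPW} and Miller, Patzt, Petersen \& Randal-Williams \cite{MPPRW} computed each moment of quadratic $L$-functions for all large $q$; see \cite{Wang} for ratios. Here we show that their homological theorems also determine the laws of the Gibbs weights and of the centred maximum.

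\subsection{The family and main results}
Let $q$ be an odd prime power. Let $D$ be uniform among the monic squarefree polynomials of degree $2g+1$ in $\F_q[t]$, and let $\chi_D=(\frac D\cdot)$. We write $\P$ and $\E$ for probability and expectation over $D$. By Weil's theorem,
\[
L(z):=\sum_{f\text{ monic}}\chi_D(f)\,(z/\sqrt q)^{\deg f}=\det(1-z\Theta)
\]
for a conjugacy class $\Theta$ in $\USp(2g)$. The circle $|z|=1$ is the critical line, and $g$ plays the role of $\log T$. Fix a compact interval $I\subset(0,\pi)$ of positive length. The field, the Gibbs measure and the overlap are
\[
X(\theta)=\log|L(e^{\ii\theta})|,\qquad
G_\beta(\mathrm d\theta)=\frac{e^{\beta X(\theta)}\1_I(\theta)\rd\theta}{\int_Ie^{\beta X}},\qquad
\rho(\theta,\theta')=\min\Big(1,\frac{\log^+|\theta-\theta'|^{-1}}{\log g}\Big).
\]
\emph{All limits, and all statements of tightness, refer to $\min(q,g)\to\infty$.} In particular one may let $g\to\infty$ first and $q\to\infty$ afterwards.

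For $\beta>2$, let $S_\beta$ be the positive stable variable with Laplace transform $\exp(-\lambda^{2/\beta})$. The normalized jumps on $[0,1]$ of the corresponding subordinator have the Poisson--Dirichlet law ${\rm PD}(2/\beta)$. The expected sum of their squares is $1-2/\beta$, see \cite{PY}.

\begin{thm}\label{thm:RSB}
Let $\beta>2$, and let $\theta_1,\dots,\theta_p$ be sampled independently from $G_\beta$. Then $(\rho(\theta_i,\theta_j))_{i,j}$ converges in law to $(\1\{\omega_i=\omega_j\})_{i,j}$, where $\omega_1,\dots,\omega_p$ are sampled independently from a ${\rm PD}(2/\beta)$ sequence of weights. In particular, weakly,
\[
\E\,G_\beta^{\times2}\{\rho\in\cdot\,\}\longrightarrow\frac2\beta\,\delta_0+\Big(1-\frac2\beta\Big)\delta_1 .
\]
\end{thm}

\begin{thm}\label{thm:max}
There is a random variable $\cZ$ with values in $(0,\infty)$, whose law depends only on $I$, such that the following holds. The median $a_{q,g}$ of $\max_IX$ equals $\log g-\frac34\log\log g+O(1)$, and
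\[
\P\big(\max_IX-a_{q,g}\le y\big)\longrightarrow \mathbf E\exp(-\cZ e^{-2y})\qquad(y\in\R).
\]
For every $\beta>2$ there are numbers $c_{\beta,q,g}\asymp1$ such that
\[
c_{\beta,q,g}\,\frac{(\log g)^{3\beta/4}}{g^{\beta-1}}\int_I|L(e^{\ii\theta})|^\beta\rd\theta\longrightarrow\cZ^{\beta/2}S_\beta
\]
in law, with $S_\beta$ independent of $\cZ$.
\end{thm}

The variable $\cZ$ arises as a limit of truncated derivative martingales of a Gaussian field. Three things are not proved here. The conjectures for $\zeta$ itself remain open. For fixed $q$ we obtain the limit laws only up to an error that tends to $0$ as $q$ grows. Finally, we do not show that the $O(1)$ term in $a_{q,g}$ converges.

\subsection{Main Propositions and Proof of the Theorems}
Put
\[
n=\lfloor\log g\rfloor,\qquad N=e^n,\qquad m_n=n-\tfrac34\log n,\qquad
\mu_\beta(\mathrm d\theta)=Ne^{\beta(X(\theta)-m_n)}\rd\theta,\qquad \cM=\max_IX-m_n .
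\]
The first proposition says that $\mu_\beta$ is carried by well separated clusters of width $O(1/N)$. It is proved by the barrier method, in a form close to \cite{Har,ABR1,ABR2}.

\begin{prop}\label{prop:loc}
Let $\beta>2$.
\begin{enumerate}
\item[(i)] The variables $\log\mu_\beta(I)$ and $\cM$ are tight.
\item[(ii)] $\P\big(\cM>\beta^{-1}\log\mu_\beta(I)+C\beta^{-1}\log\beta\big)\to0$, where $C$ is an absolute constant.
\item[(iii)] For every $\e>0$ there are $R,\eta>0$ such that
\[
\limsup\P\big(\mu_\beta^{\times2}\{(\theta,\theta')\in I^2:R/N<|\theta-\theta'|<\eta\}>\e\big)\le\e ,
\]
and such that $\limsup\P(\mu_\beta(B)>\e)\le\e$ for every finite union of intervals $B\subset I$ of total length at most $\eta$.
\end{enumerate}
\end{prop}

The second proposition gives the law of the cluster masses. The main new ingredient is Lemma~\ref{lem:decor}. It says that the microscopic shapes of $X$ around distant peaks are independent of each other and of the low frequencies. This is the step that is out of reach for $\zeta$. Given the lemma, we condition on the lowest frequencies as in \cite{BDZ,MRV}. Below, $\G$ denotes expectation or probability for a sequence of independent standard Gaussian variables.

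\begin{prop}\label{prop:Laplace}
Fix $\Lambda>1$, $\e>0$ and finitely many values $\beta>2$. There are
\begin{itemize}
\item a partition $(B_b)$ of $I$ into finitely many intervals of length at most $\e$,
\item nonnegative functions $\cD_b$ of the Gaussian sequence, which do not depend on $q,g,\beta$,
\item bounded numbers $c_\beta=c_\beta(q,g)\ge0$,
\end{itemize}
such that $\limsup\G(c_\beta\max_b\cD_b>\e)\le\e$ and, for all $\lambda_b\in[\Lambda^{-1},\Lambda]$,
\begin{equation}\label{eq:Laplace}
\limsup\Big|\E\exp\Big(-\sum_b\lambda_b\,\mu_\beta(B_b)\Big)-\G\exp\Big(-c_\beta\sum_b\lambda_b^{2/\beta}\cD_b\Big)\Big|\le\e .
\end{equation}
\end{prop}

Section~\ref{sec:est} contains the estimates on the family. The two propositions are proved in Sections~\ref{sec:loc} and~\ref{sec:Laplace}.

\begin{proof}[Proof of Theorem~\ref{thm:RSB}]
Apply Proposition~\ref{prop:Laplace} with $\e_i\to0$ and $\Lambda_i\to\infty$, and write $\cD^{(i)}=\sum_b\cD_b$. Any sequence of pairs $(q,g)$ has a subsequence along which $\mu_\beta(I)$ converges in law and, for each $i$, the number $c_\beta$ has a limit $c_i$. We work along it.

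Give each $B_b$ one of $k$ colours, independently and uniformly, and let $\mu^{(1)},\dots,\mu^{(k)}$ be the $\mu_\beta$-masses of the colours. Fix $\lambda_1,\dots,\lambda_k>0$ and average \eqref{eq:Laplace} over the colourings. Since $c_\beta\max_b\cD_b\le\e_i$ with high probability,
\[
\E\exp\Big(-\sum_l\lambda_l\mu^{(l)}\Big)=\G\exp\Big(-\frac{c_i\cD^{(i)}}k\sum_l\lambda_l^{2/\beta}\Big)+O(\e_i)+o(1).
\]
By the case $k=1$ and Proposition~\ref{prop:loc}(i), $c_i\cD^{(i)}$ converges in law to a variable $\cZ_\beta$ with values in $(0,\infty)$, and
\begin{equation}\label{eq:stable}
\mu_\beta(I)\longrightarrow\cZ_\beta^{\beta/2}S_\beta .
\end{equation}
For general $k$, the vector $(\mu^{(l)})_l$ converges to $(\cZ_\beta/k)^{\beta/2}$ times a vector of independent copies of $S_\beta$. Here $i\to\infty$ after $q,g\to\infty$. After normalization, this limit is also the vector of colour masses of a ${\rm PD}(2/\beta)$ sequence whose weights are coloured in the same way.

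Hence the partition of $\{1,\dots,p\}$ according to the colours of the $\theta_j$ converges to the partition according to the colours of the $\omega_j$. The probability that two distinct sampled intervals, or two distinct sampled weights, share a colour is at most $p^2/k$. Let $k\to\infty$. It follows that the partition according to the intervals containing the $\theta_j$ converges to the partition according to the values of the $\omega_j$.

By Proposition~\ref{prop:loc}(i) and (iii), with probability close to one, samples in the same interval are at distance $O(1/N)$, and no sample is close to an endpoint of an interval. So the overlap is $1-o(1)$ within an interval and $o(1)$ between different intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
The variables $\cD^{(i)}$ do not depend on the subsequence, and they can be chosen to serve two values of $\beta$ at once. Limits in $(0,\infty)$ of different multiples of one sequence are proportional in law. So every $\cZ_\beta$ in \eqref{eq:stable} has the law of $c'_\beta\cZ$ for one fixed $\cZ$. The constant $c'_\beta$ may depend on the subsequence, but by tightness it stays in a compact subset of $(0,\infty)$. This proves the second assertion.

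For the first, pass to a subsequence along which $\cM$ converges in law and \eqref{eq:stable} holds for all integers $\beta\ge3$. We have $\mu_\beta(I)\le e^{(\beta-3)\cM}\mu_3(I)$. Together with Proposition~\ref{prop:loc}, this shows that $\cM-\beta^{-1}\log\mu_\beta(I)\to0$ in probability when $\beta\to\infty$ after $q,g\to\infty$.

The formula $\mathbf ES_\beta^{-2t/\beta}=\Gamma(1+t)/\Gamma(1+2t/\beta)$ shows that $S_\beta^{-2/\beta}$ converges in law to a standard exponential variable $\mathbf e$. Thus $\cM$ converges to $\frac12\log(c\cZ/\mathbf e)$ for some $c>0$, with $\mathbf e$ independent of $\cZ$. The distribution function of this limit is $\mathbf E\exp(-c\cZ e^{-2y})$, which is continuous and strictly increasing. Centring at the median removes $c$. It remains to normalize $\cZ$ so that $\mathbf Ee^{-\cZ}=1/2$.
\end{proof}

\section{Estimates on the family}\label{sec:est}

We assume throughout that $q$ and $g$ are large in terms of all fixed parameters. Constants may depend on $I$ and $\beta$. Since $I$ is arbitrary, each statement may also be applied to a slightly larger interval.

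Let $p_k=\operatorname{tr}\Theta^k$ and $\xi_k=-(p_k+\1_{k\text{ even}})/\sqrt k$. Then $X=\bar X+X^\circ$ on $(0,\pi)$, where
\[
\bar X(\theta)=-\tfrac12\log(2\sin\theta),\qquad X^\circ(\theta)=\sum_{k\ge1}\frac{\xi_k\cos k\theta}{\sqrt k}.
\]
A \emph{polynomial} means a polynomial in the $\xi_k$. Its \emph{length} is its degree when $\xi_k$ is given weight $k$. Under $\G$ the $\xi_k$ are independent standard Gaussians, and $\|\cdot\|_2$ is the corresponding norm. Haar measure on $\USp(2g)$ is denoted by $\mathrm d\Theta$.

\subsection{Comparison with Haar measure}
The universal symplectic characters $\spc_\lambda$ with $|\lambda|\le k$ form a basis of the polynomials of length at most $k$. On any symplectic group whose rank is at least the number of rows of $\lambda$, $\spc_\lambda$ specializes to the irreducible character $\chi_\lambda$, see \cite{KT}. Under Haar measure the $\xi_k$ converge in moments to independent standard Gaussians as the rank grows \cite{DS}. So the $\spc_\lambda$ are orthonormal for $\G$.

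Let $V_h$ be the span of the $\spc_\lambda$ with at most $h$ rows. It is also the span of the products of at most $h$ complete symmetric functions. Hence $V_h$ contains all polynomials of length at most $h$, it is invariant under translations of the $\xi_k$, and $V_hV_{h'}\subset V_{h+h'}$. For $Q\in V_g$ we have $\int Q\rd\Theta=\G Q$.

If $Q=\sum\widehat Q(\lambda)\chi_\lambda$ on $\USp(2g)$, put $\|Q\|_*=\sum|\widehat Q(\lambda)|\chi_\lambda(1)$. This norm is submultiplicative. We have $-\sum p_kz^k=zL'(z)/L(z)$, and the coefficients of $L$ and $1/L$ are, up to sign, characters of exterior and symmetric powers. So $\|p_k\|_*\le ku^{-k}(\frac{1+u}{1-u})^{2g}$ for $0<u<1$. Taking $u=\min(\frac12,\frac kg)$ gives
\begin{equation}\label{eq:pk}
\|p_k\|_*\le\exp\big(Ck\log(2+g/k)\big).
\end{equation}

The deep arithmetic input is the following.

\begin{thm}[\cite{BDPW,MPPRW}]\label{thm:hom}
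There are absolute constants $c,C>0$ such that, for all large $g$, all odd $q$, and all $\lambda$ with at most $g$ rows and $|\lambda|>g/2$,
\[
|\E\chi_\lambda(\Theta)|\le C^gq^{-cg}\chi_\lambda(1).
\]
\end{thm}

We recall how this comes out of those papers. The stable homology of the braid groups with coefficients in the representation $\lambda$ vanishes in degrees below $|\lambda|/4$ \cite{BDPW}. The homology of the braid group on $2g+1$ strands is stable in a range of degrees that is linear in $g$ and independent of $\lambda$ \cite{MPPRW}. It therefore vanishes in degrees $i<2cg$. In any degree $i$ its dimension is at most $\binom{2g}i\chi_\lambda(1)$. By the trace formula and Deligne's bounds, degree $i$ contributes at most a constant times $q^{-i/2}$ times this dimension. The same estimate yields the moment asymptotics in those papers; see also \cite{Wang}.

The next lemma replaces the family by Haar measure with a signed density that accounts for the small primes. A related weighted model was proposed by Sawin \cite{Saw}. For a multi-index $\mathbf a$, let $\|\mathbf a\|=\sum ka_k$ and $H_{\mathbf a}=\prod_kk^{a_k/2}\mathrm{He}_{a_k}(\xi_k)$, where $\mathrm{He}$ denotes the monic Hermite polynomials. Thus $\G[H_{\mathbf a}Q]=\G[\partial^{\mathbf a}Q]$ with $\partial_k=\sqrt k\,\partial/\partial\xi_k$.

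\begin{lem}\label{lem:A}
There are numbers $c_{\mathbf a}\ll q^{-\|\mathbf a\|/10}$, with $c_0=1$, such that $A=\sum_{\|\mathbf a\|\le g/2}c_{\mathbf a}H_{\mathbf a}$ satisfies
\begin{align}
\E Q&=\G[AQ]+O(C^gq^{-g/2}\|Q\|_2)&&\text{if $Q$ has length at most $g/2$},\label{eq:short}\\
\E Q&=\int AQ\rd\Theta+O(C^gq^{-cg}\|Q\|_*)&&\text{for every polynomial $Q$}.\label{eq:long}
\end{align}
\end{lem}

\begin{proof}
The Euler product gives $-p_k=q^{-k/2}\sum_{d\mid k}d\sum_{\deg P=d}\chi_D(P)^{k/d}$, the inner sum being over monic primes. Let $\mathbf E$ denote the model in which the $\chi_D(P)$ are replaced by independent symmetric variables $\chi(P)\in\{0,\pm1\}$ that vanish with probability $1/(q^{\deg P}+1)$. For finitely supported $t$, define the $c_{\mathbf a}$ by
\[
\mathcal A(t)=\mathbf E\exp\Big(\sum_k\frac{t_k\xi_k}{\sqrt k}-\sum_k\frac{t_k^2}{2k}\Big)=\sum_{\mathbf a}c_{\mathbf a}t^{\mathbf a}.
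\]
Suppose $|t_k|\le q^{k/10}$. A prime of degree $d$ contributes $\frac12(t_d^2+t_{2d})q^{-d}+O(q^{-8d/5})$ to $\log\mathcal A$. There are $q^d/d+O(q^{d/2})$ such primes. The main terms cancel against $\sum t_k^2/2k$ and $\sum_{k\text{ even}}t_k/k$, so $\log\mathcal A\ll\sum_dq^{-3d/10}$. Cauchy's formula now bounds $c_{\mathbf a}$. Comparing generating functions shows that $\G[AQ]=\mathbf EQ$ whenever $Q$ has length at most $g/2$.

For monic $f$, let $\psi=(\frac\cdot f)$. The generating function of $\psi(D)$ over squarefree $D$ is $L(u,\psi)/L(u^2,\psi^2)$. By Weil's theorem it is $O(C^{\deg f})$ on $|u|=q^{-1/2}$. Inside this circle it has a pole only when $f$ is a square, at $u=1/q$. Extracting the coefficient of $u^{2g+1}$ gives the standard estimate
\[
\E\chi_D(f)=\mathbf E\chi(f)+O(C^{\deg f}q^{-g}).
\]
There are at most $2^g$ multi-indices with $\|\mathbf a\|\le g/2$. For each of them, $H_{\mathbf a}/\|H_{\mathbf a}\|_2$ is a combination of the $\chi_D(f)$ with $\deg f\le g/2$, whose coefficients have absolute sum at most $(C\sqrt q)^{g/2}$. This proves \eqref{eq:short}.

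It suffices to check \eqref{eq:long} for $Q=\chi_\lambda$. If $|\lambda|\le g/2$, use \eqref{eq:short} for $\spc_\lambda$, noting that $A\,\spc_\lambda\in V_g$. If $|\lambda|>g/2$, the integral vanishes and Theorem~\ref{thm:hom} applies.
\end{proof}

We also need a twisted form of the ratios formula of \cite{CFS}. The proof is in the spirit of Bump \& Gamburd \cite{BG}.

\begin{lem}\label{lem:ratio}
Let $Q$ have length at most $g-M$. For generic $z_1,\dots,z_M$ and for $|w_1|,\dots,|w_M|<1$,
\[
\int Q\prod_{a=1}^M\frac{L(z_a)}{L(w_a)}\rd\Theta=\sum_{\epsilon\in\{\pm1\}^M}\prod_az_a^{g(1-\epsilon_a)}\ \mathcal R(x,w)\ \G\big[Q(\xi+\sigma)\big].
\]
Here $x_a=z_a^{\epsilon_a}$, $\sigma_k=k^{-1/2}\sum_a(x_a^k-w_a^k)$, and
\[
\mathcal R(x,w)=\frac{\prod_{a,b}(1-x_aw_b)}{\prod_{a\le b}(1-x_ax_b)\prod_{a<b}(1-w_aw_b)} .
\]
\end{lem}

\begin{proof}
Write $p_k(y)=\sum_ay_a^k$, and regard polynomials as functions of $p=(p_k)$. We first show that for $U\in V_g$,
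\begin{equation}\label{eq:numer}
\int U\prod_aL(z_a)\rd\Theta=\sum_\epsilon\prod_az_a^{g(1-\epsilon_a)}\prod_{a\le b}(1-x_ax_b)^{-1}\ \G\big[U(p-p(x))\big].
\end{equation}
Let $u_j^{\pm1}$ be the eigenvalues of $\Theta$. Put $\Delta_l(y)=\det(y_i^{l_j}-y_i^{-l_j})$, and let $\delta$ be the staircase $(h,\dots,1)$ of the appropriate size. The Weyl denominator formula gives
\[
\prod_az_a^{-g}L(z_a)=\frac{\Delta_\delta(z,u)}{\Delta_\delta(z)\Delta_\delta(u)}.
\]
Expand $\widetilde U(p)=U(p-p(z)-p(z^{-1}))\in V_g$ as $\sum r_\mu\spc_\mu$. Then $U=\sum r_\mu\Delta_{\mu+\delta}(z,u)/\Delta_\delta(z,u)$.

Now expand $\Delta_{\mu+\delta}(z,u)$ along the rows belonging to $u$. By orthogonality of characters, only the minor $\Delta_\delta(u)$ survives the integration, and it occurs only when $\mu$ has at most $M$ rows. Therefore
\[
\int U\prod_az_a^{-g}L(z_a)\rd\Theta=\sum_\mu r_\mu\frac{\Delta_{\mu+\delta+g}(z)}{\Delta_\delta(z)}
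=\sum_\epsilon\prod_ax_a^{-g}\prod_{a\le b}(1-x_ax_b)^{-1}\sum_\mu r_\mu s_\mu(x^{-1}),
\]
where $s_\mu$ is the Schur function. Littlewood's identity reads
\[
\sum_\mu\spc_\mu\,s_\mu(y)=\prod_{a<b}(1-y_ay_b)\exp\Big(\sum_k\frac{p_kp_k(y)}k\Big),
\]
and its right side is the Gaussian density of the translation $p\mapsto p+p(y)$. So $\sum r_\mu s_\mu(x^{-1})=\G[\widetilde U(p+p(x^{-1}))]=\G[U(p-p(x))]$. This proves \eqref{eq:numer}.

Apply \eqref{eq:numer} to the Taylor coefficients in $w$ of $Q\exp(\sum_kp_kp_k(w)/k)$, which lie in $V_g$. One more Gaussian translation gives the lemma.
\end{proof}

\subsection{Weights and cells}
Block $j$ is the set of integers $k$ with $e^{j-1}<k\le e^j$. Put
\[
Y_j(\theta)=\sum_{k\in\text{block }j}\frac{\xi_k\cos k\theta}{\sqrt k},\qquad W_k=\sum_{j\le k}Y_j,\qquad \ell_j=\min(j,n-j).
\]
Under $\G$, for $\theta\ne\theta'$ in $I$,
\begin{equation}\label{eq:cov}
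\operatorname{Var}Y_j(\theta)=\tfrac12+O(e^{-j}),\qquad\operatorname{Cov}(Y_j(\theta),Y_j(\theta'))\ll\frac{e^{-j}}{|\theta-\theta'|}.
\end{equation}

A \emph{weight} is a product $F=\prod_{j\in\mathcal J}F_j$ of length at most $g/4$, where $F_j\ge0$ is a polynomial in the variables of block $j$ satisfying
\[
\deg F_j\ll\ell_j^{21},\qquad\G F_j^2\le e^{O(\ell_j^6)}(\G F_j)^2 .
\]
For fixed $r$ we also allow the blocks $j\le r$ to be merged into a single block, with index $r$, that carries a fixed nonnegative polynomial.

Let $a=(a_k)$ be a complex sequence. Write $\kappa_j(a)$ for its Euclidean norm on block $j$. If $F_j$ depends only on certain real linear forms, write $\kappa_j'(a)\le\kappa_j(a)$ for the norm of the projection of $a$ on their span.

\begin{lem}\label{lem:shift}
Let $F$ be a weight, let $a_k\ll2^k$, and put $\Sigma=\sum_{j\in\mathcal J}\kappa_j'(\ell_j^3+\kappa_j')$. Then
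\[
|\G[F(\xi+a)]|\le e^{O(\Sigma)}\G F,\qquad\G[(AF)(\xi+a)]=\G[F(\xi+a)]+o(1)\,e^{O(\Sigma)}\G F .
\]
In particular $\E F=(1+o(1))\G F$.
\end{lem}

\begin{proof}
In block $j$ we may replace $a$ by its projection, of norm $\kappa'$. Then $|\G F_j(\xi+a)|\le e^{\kappa'^2/2}\G[F_je^{\operatorname{Re}a\cdot\xi}]$. For $u\ge1$, the inequalities of Jensen and Cauchy--Schwarz give
\[
\frac{\G[F_je^{\operatorname{Re}a\cdot\xi}]}{\G F_j}\le\Big(\frac{\|F_j\|_2}{\G F_j}\,e^{u^2\kappa'^2}\Big)^{1/u}.
\]
The choice $u=1+\ell_j^3/\kappa'$ yields the first bound.

Let $t_k=\sqrt k\,a_k$ and $\Phi(x)=\G[F(\xi+a+(\sqrt k\,x_k)_k)]$. Gaussian integration by parts gives
\[
\G[(AF)(\xi+a)]=\sum_{\|\mathbf a\|\le g/2}c_{\mathbf a}\,(t+\partial_x)^{\mathbf a}\Phi(0).
\]
On the polydisc $|x_k|\le q^{-k/40}$, the first bound gives $\Phi\ll e^{O(\Sigma)}\G F$. The degree of $\Phi$ in $x_k$ is at most $q^{k/40}$, and $|t_k|\le q^{k/20}$. By Cauchy's estimates, the term $\mathbf a$ is $O(2^{\|\mathbf a\|}q^{-\|\mathbf a\|/20})e^{O(\Sigma)}\G F$. The sum of these terms over $\mathbf a\neq0$ is $o(1)e^{O(\Sigma)}\G F$. The last assertion follows from \eqref{eq:short}, since $\|F\|_2\le e^{n^C}\G F$.
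\end{proof}

\begin{lem}\label{lem:mom}
Let $F$ be a weight and let $S=\sum_{k\le K}a_k\xi_k$ be real. Put $\mathfrak s=\|a\|_2+\sum_{j\in\mathcal J}\ell_j^3\kappa_j(a)$. If $2mK\le g/4$ and $\lambda a_k\ll2^k$, then
\[
\E[FS^{2m}]\ll(2m)!\,\lambda^{-2m}e^{O(\lambda^2\mathfrak s^2)}\,\G F .
\]
In particular $\E[F|S|]\ll\mathfrak s\,\G F$ if $K\le g/8$.
\end{lem}

\begin{proof}
We have $\G[AFe^{zS}]=e^{z^2\|a\|_2^2/2}\,\G[(AF)(\xi+za)]$. Lemma~\ref{lem:shift} and Cauchy's formula on $|z|=\lambda$ give the stated bound for $\G[AFS^{2m}]$. By hypercontractivity, $\|FS^{2m}\|_2\le e^{n^C}(Cm)^m\|a\|_2^{2m}\G F$. Also $(\lambda\|a\|_2)^{2m}\le m!\,e^{\lambda^2\mathfrak s^2}$. So the error in \eqref{eq:short} is smaller than the stated bound. For the last assertion take $m=1$ and $\lambda=1/\mathfrak s$.
\end{proof}

Let $\gamma$ be the law $\mathcal N(0,\frac12)$. A \emph{grid interval} in block $j$ is an interval $[i\ell_j^{-2},(i+1)\ell_j^{-2})\subset[-4\ell_j^2,4\ell_j^2]$ with $i\in\mathbb Z$. A \emph{cell} is an event
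\[
\cC=\bigcap_{(j,\theta)}\{Y_j(\theta)\in J_{j,\theta}\},
\]
where the $J_{j,\theta}$ are grid intervals and $s<j\le n-s$. We require that each block $j$ be used with at most $m$ points $\theta$, at mutual distances at least $e^{-j}\ell_j^6$. Put $\gamma(\cC)=\prod\gamma(J_{j,\theta})$. As in \cite{ABR1,ABR2}, we approximate cells by polynomials.

\begin{lem}\label{lem:cell}
Let $s\ge s_0(m)$. There are weights $F_\cC$ and $F_\cC^{j,\theta}$ such that
\[
\1_\cC\le F_\cC\le\1_\cC+\sum_{(j,\theta)}F_\cC^{j,\theta},\qquad\G F_\cC=(1+O_m(1/s))\gamma(\cC),\qquad\G F_\cC^{j,\theta}\ll_m\ell_j^{-2}\gamma(\cC).
\]
Consequently $\P(\cC)=(1+O_m(1/s)+o(1))\gamma(\cC)$. One may also intersect $\cC$ with a fixed cube in the variables $(\xi_k)_{k\le e^s}$. This multiplies $\gamma(\cC)$ by the Gaussian measure of the cube, and adds an arbitrarily small relative error.
\end{lem}

\begin{proof}
Let $\ell=\ell_j$ and let $J$ be a grid interval. Let $J^+$ and $J^-$ be $J$ enlarged and shrunk by $\ell^{-4}$ at each end. Convolve $\1_{J^\pm}$ with the density proportional to $e^{-\ell^{14}x^2}$. Then discard the frequencies beyond $\ell^{10}$, and let $T^\pm$ be the Taylor polynomial of the result of degree less than $v=2\ell^{21}$.

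The first step changes the function by at most $e^{-\ell^5}$ at distance at least $\ell^{-4}$ from $\partial J^\pm$. The second changes it by at most $e^{-\ell^5}$. The third changes it by at most $E(x)=\ell^{10}(\ell^{10}x)^v/v!\le e^{-\ell^5}e^{x^2/10}$. Put $P^\pm=T^\pm\pm(3e^{-\ell^5}+E)$. Then
\begin{equation}\label{eq:Ppm}
P^-+e^{-\ell^5}\le\1_J\le P^+-e^{-\ell^5},\qquad|P^\pm-\1_J|\le\1\{\operatorname{dist}(x,\partial J)\le2\ell^{-4}\}+8e^{-\ell^5}e^{x^2/10}.
\end{equation}
The coefficients of $P^\pm$ have absolute sum at most $e^{\ell^{11}}$.

Let $F_\cC=\prod P^+_{j,\theta}(Y_j(\theta))$. Let $F_\cC^{j,\theta}$ be the same product with one factor replaced by $P^+-P^-$. The pointwise inequalities follow by telescoping. The length is at most $2m\sum_j\ell_j^{21}e^j$, which is at most $g/8$ for large $s$. In block $j$ the mean is at least $e^{-m\ell^5}$ and the mean square is $O_m(1)$, so these products are weights.

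By \eqref{eq:cov}, the joint density of the $Y_j(\theta)$ in block $j$ is $1+O_m(\ell^{-2})$ times the product density on $[-5\ell^2,5\ell^2]^m$. The boundary zone in \eqref{eq:Ppm} has $\gamma$-measure $O(\ell^{-2}\gamma(J))$. The last term in \eqref{eq:Ppm} is negligible because $\gamma(J)\ge e^{-17\ell^4}$. This gives the Gaussian means, and Lemma~\ref{lem:shift} gives $\P(\cC)$. For a cube, use the same construction in each coordinate with a large fixed $\ell$.
\end{proof}

Since $\sum_{s<j\le n-s}\ell_j^{-2}\ll1/s$, the partial sums of the $Y_j$ vary by $O(1/s)$ on a cell.

\subsection{Random walks}
Let $\alpha=m_n/n$. We call $Z_k(\theta)=\alpha k-W_k(\theta)$ the \emph{depth} of $\theta$ at time $k$. Suppose the $Y_j$ are independent with law $\gamma$. Consider $h\le n$ steps of the depth, with total increment $\Delta$. Their density with respect to a centred walk $(S_i)$ with steps of law $\gamma$ is
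\begin{equation}\label{eq:tilt}
e^{-\alpha^2h+2\alpha\Delta},\qquad\text{where}\quad e^{-\alpha^2h}\asymp e^{-h}n^{3h/2n}\ll e^{-h}(1+h)^{3/2}.
\end{equation}
For $a\ge0$ let $\mathcal P_{a,h}=\{a+S_i\ge0\text{ for all }i\le h\}$. We use the classical ballot estimates (see e.g.\ \cite{AS}): for $b\ge0$,
\begin{equation}\label{eq:ballot}
\begin{gathered}
\mathbf P(\mathcal P_{a,h})\ll\frac{1+a}{h^{1/2}},\qquad
\mathbf E[1+a+S_h;\mathcal P_{a,h}]\ll1+a,\\
\mathbf P(\mathcal P_{a,h},\ a+S_h\in[b,b+1])\ll\frac{(1+a)(1+b)}{h^{3/2}}.
\end{gathered}
\end{equation}
The last probability is $\gg h^{-3/2}$ when $a=b=1$.

For $a\ge1$, decompose according to the time $t$ at which the walk attains its minimum. This gives
\[
\mathbf P(S_i\ge-a-i^{1/5}\text{ for }i\le h)\ll\sum_{t\le h}\frac{(a+t^{1/5})^2}{(1+t)^{3/2}(1+h-t)^{1/2}}\ll\frac{a^2}{h^{1/2}}.
\]
Apply this bound to the first third of the walk and to its reversed last third, and bound the density of the middle third by $O(h^{-1/2})$. For $a,b\ge1$ and any unit interval $J$ we obtain
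\begin{equation}\label{eq:bump}
\mathbf P\big(S_i\ge-a-i^{1/5}\text{ and }S_{h-i}-S_h\ge-b-i^{1/5}\text{ for }i\le h/3,\ S_h\in J\big)\ll a^2b^2h^{-3/2}.
\end{equation}

\section{Proof of Proposition \ref{prop:loc}}\label{sec:loc}

In this section, constants do not depend on $s$ unless we say so. By Carneiro \& Vaaler \cite{CV}, there is an even trigonometric polynomial of degree $K$ that majorizes $\log|1-e^{\ii\theta}|$ and has mean $\frac{\log2}{K+1}$. Its Fourier coefficients therefore differ from those of $\log|1-e^{\ii\theta}|$ by at most $\frac{\log2}{K+1}$. Summing over the eigenvalues gives
\begin{equation}\label{eq:major}
X(\theta)\le\frac{2g\log2}{K+1}-\sum_{k\le K}\Big(\frac1k+O\Big(\frac1K\Big)\Big)p_k\cos k\theta .
\end{equation}
Taking $K=\lfloor\sqrt g\rfloor$ and using Lemma~\ref{lem:mom}, we see that $X\le g^{2/3}$ on the whole circle with probability $1-o(1)$.

Let $\phi$ be a probability density on the circle with $\phi\le Bg$ everywhere and $\phi\ll1/g$ outside $(-\eta,\eta)$. On the event above, Jensen's inequality applied to $(X-m_n)\1_{(\theta-\eta,\theta+\eta)}$ gives
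\begin{equation}\label{eq:Jensen}
\exp\big(\beta(\phi*X(\theta)-m_n)\big)\ll B\,\mu_\beta([\theta-\eta,\theta+\eta])+o(1).
\end{equation}
For $0<u<1$ we have $|1-e^{\ii\theta}|\le u^{-1/2}|1-ue^{\ii\theta}|$. So the Poisson kernel $\phi$ of radius $u=e^{-1/(\beta g)}$ satisfies $X\le1/\beta+\phi*X$. Writing $I^\eta$ for the $\eta$-neighbourhood of $I$, we get, with probability $1-o(1)$,
\begin{equation}\label{eq:maxbeta}
e^{\beta\cM}\le C\beta\,\mu_\beta(I^\eta)+o(1).
\end{equation}

\begin{lem}\label{lem:excess}
Let $s$ be large, let $n/2\le k\le n-s$, and put $d=n-k$. Let $\cC$ be a cell with one point $\theta_j$ in each block $s<j\le k$, where $|\theta-\theta_j|\le2e^{-j}\ell_j^{-5}$. Then, with $C_0=C_0(\beta)$,
\[
\E\Big[\1_\cC\exp\beta\Big(X(\theta)-\sum_{s<j\le k}Y_j(\theta_j)\Big)\Big]\ll e^{C_0d}\gamma(\cC).
\]
\end{lem}

\begin{proof}
On $\cC$, the expression in parentheses is at most $2g$. We bound the probability that it exceeds a large $z\le2g$. Use \eqref{eq:major} with $K=\lfloor8g/z\rfloor$. The blocks $j>\lceil\log K\rceil$ contribute $O(\log^3z)$ on $\cC$. So the event implies $S>z/2$, where $S=\sum_{i\le3K}a_i\xi_i$ is the linear part of \eqref{eq:major} minus the remaining $Y_j(\theta_j)$.

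We have $\sqrt i\,a_i\ll1$ for all $i$. In the blocks $s<j\le k$ we have $\sqrt i\,a_i\ll i/K+\ell_j^{-5}$. Hence $\mathfrak s^2\ll d+\log^6z$ for the weight $F_\cC$. Apply Lemma~\ref{lem:mom} with $m=\lfloor z/200\rfloor$. The probability is
\[
\ll\lambda^{-2m}\exp\big(C\lambda^2(d+\log^6z)\big)\gamma(\cC).
\]
For a large fixed $\lambda$ this is $\ll e^{C_0d-(\beta+1)z}\gamma(\cC)$.
\end{proof}

Call $\theta$ \emph{$(s,y)$-good} if
\begin{equation}\label{eq:good}
\begin{gathered}
Z_k(\theta)\ge100\log\ell_k-y\quad(s\le k\le n-s),\qquad|Z_s(\theta)|\le y,\qquad|Z_{n-s}(\theta)|\le y,\\
|Y_j(\theta)|\le2\ell_j^2\quad(s<j\le n-s).
\end{gathered}
\end{equation}
Call it \emph{nearly good} if \eqref{eq:good} holds with $y$ increased by a fixed constant and with $3\ell_j^2$ in place of $2\ell_j^2$. Let $\bar\mu$ be the convolution of $\mu_\beta$ with the uniform law on $[-1/N,1/N]$.

\begin{lem}\label{lem:trunc}
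The variables $\mu_\beta(I)$ and $\cM$ are tight from above. For every $\e>0$ there are $s$ and $y$, with $s$ as large as we wish, such that
\[
\limsup\P\big(\bar\mu\{\theta\in I\text{ not $(s,y)$-good}\}>\e\big)\le\e .
\]
\end{lem}

\begin{proof}
As in \cite{Har}, we discretize each scale separately. Let $\theta_j$ be $\theta$ rounded down to a multiple of the largest power of $2$ below $e^{-j}\ell_j^{-5}$. Then $\theta_k$ determines $\theta_j$ for $s<j\le k$, and it takes $O(e^k\ell_k^5)$ values. Put $\widetilde Z_k=\sum_{s<j\le k}(\alpha-Y_j(\theta_j))$. Stop $\theta$ at the first $k\in(s,n-s]$ at which one of the following happens, checked in this order:
\[
\text{(a) }|Y_k(\theta_k)|>\ell_k^2;\qquad\text{(b) }\widetilde Z_k<-s-10\log\ell_k;\qquad\text{(c) }k\ge n/2\text{ and }\widetilde Z_k>C_1(n-k).
\]
If $\theta$ is never stopped, call it a \emph{survivor}.

Consider the paths that are not stopped before $k$ and that satisfy $|Y_k(\theta_k)|\le\ell_k^2$ and $\widetilde Z_k\in[z,z+1]$. They are covered by cells of total $\gamma$-measure
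\begin{equation}\label{eq:star}
\ll e^{s-k+2\alpha z}s^2\ell_k^2(1+|z|)^2 .
\end{equation}
For $k<n/2$ this follows from \eqref{eq:tilt}. For $k\ge n/2$ it follows from \eqref{eq:tilt} and \eqref{eq:bump}, with $a\ll s$ and $b\ll\ell_k+|z|$.

\emph{Stops of type (b).} Sum \eqref{eq:star} over $z\le-s-10\log\ell_k$, over $\theta_k$ and over $k$. The probability that some $\theta$ is stopped by (b) is $O(e^{-s/2})$.

\emph{Stops of type (a).} Use the weight $(Y_k(\theta_k)/\ell_k^2)^{2\ell_k^3}$, whose Gaussian mean is at most $e^{-\ell_k^3}$. For $k\le n/2+1$, a union bound over $\theta_k$ suffices. For larger $k$, multiply this weight by the weights of the cells up to time $k-1$. Since $\widetilde Z_{k-1}\le C_1(\ell_k+1)$, these cells have total measure $e^{-k+O(\ell_k)}$ by \eqref{eq:star}. So, once $C_1$ is fixed and $s$ is large, the probability that some $\theta$ is stopped by (a) is $O(e^{-s})$.

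\emph{Stops of type (c), and survivors.} By Lemma~\ref{lem:excess} and \eqref{eq:star}, the expected $\bar\mu$-mass of the points that reach time $k=n-d$ at depth in $[z,z+1]$, with $|Y_k(\theta_k)|\le\ell_k^2$, is
\[
\ll e^{(C_0+3)d}(1+|z|)^2e^{(2\alpha-\beta)z}.
\]
Recall that $\beta>2$. If $C_1$ is large in terms of $\beta$, the points stopped by (c) have expected mass $O(e^{-s})$. The survivors have expected mass $O_s(1)$. So $\bar\mu(I)$ is tight. Applying this to a larger interval shows that $\mu_\beta(I)$ is tight, and \eqref{eq:maxbeta} then bounds $\cM$ from above.

It remains to treat the survivors that are not good. Fix $s$. With probability close to one, the density of $\bar\mu$ is $O(N)$. It is therefore enough to show that such survivors have expected Lebesgue measure at most $\e'/N$, for any given $\e'$. By \eqref{eq:star}, all survivors together have expected measure $O_s(1/N)$. We discard three sets.

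First, $\sup_\theta|W_s(\theta)|\le t$ with probability close to one if $t$ is large. Second, Lemma~\ref{lem:mom} gives $\E[F_\cC|Y_j(\theta)-Y_j(\theta_j)|]\ll\ell_j^{-2}\gamma(\cC)$. So the survivors with $\sum_j|Y_j(\theta)-Y_j(\theta_j)|>t$ have expected measure $O_s(1/(tN))$. Third, apply \eqref{eq:bump} on $[s,k]$ and on $[k,n-s]$. For $\ell_k\ge2s$, the survivors with $\widetilde Z_k\le100\log\ell_k$ have expected measure $\ll_sN^{-1}\ell_k^{-3/2}\log^5\ell_k$. The sum of this over $\ell_k\ge s'$ is small compared with $1/N$ if $s'$ is large.

Take $s'\ge t$. Every remaining survivor is $(s',y)$-good, for some $y$ depending on $s$, $s'$ and $t$.
\end{proof}

\begin{lem}\label{lem:multi}
Fix $s,y,m$, and let $\mathcal G(\theta)$ be the event that $\theta$ is nearly good. Then
\[
N^m\int_{I^m}\P\Big(\bigcap_i\mathcal G(\theta_i)\Big)\rd\theta\ll1 .
\]
If the $\theta_i$ are at mutual distances at least $\delta$, then $N^m\P(\bigcap_i\mathcal G(\theta_i))\ll_\delta1$. Moreover,
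\[
\lim_{R\to\infty,\ \eta\to0}\ \limsup\ N^2\iint_{R/N<|\theta-\theta'|<\eta}\P(\mathcal G(\theta)\cap\mathcal G(\theta'))\rd\theta\rd\theta'=0 .
\]
\end{lem}

\begin{proof}
Increasing $s$ and $y$, we may assume that $s\ge s_0(m)$. Let $b_i$ be the largest $j\in(s,n-s]$ such that $|\theta_i-\theta_{i'}|<e^{-j}\ell_j^6$ for some $i'<i$. Put $b_i=s$ if there is none. At the point $\theta_i$, keep only the blocks $j>b_i$. Lemma~\ref{lem:cell} then bounds the probability by $O(\prod_i\pi(b_i))$. Here $\pi(b)$ is the $\gamma$-measure of the cells, in blocks $j>b$, that meet the end of a nearly good path.

Such a path starts from a depth $z\ge z_b=100\log\ell_b-O(1)$, stays above $-O(1)$, and ends at depth $O(1)$. By \eqref{eq:tilt} and \eqref{eq:ballot},
\begin{equation}\label{eq:pi}
\pi(b)\ll_y e^{b+s-n}\sum_{z\ge z_b}(1+|z|)e^{-2\alpha z}\ll_{s,y}e^{b-n}\ell_b^{-100}.
\end{equation}
Given the earlier points, the set of $\theta_i$ with $b_i=b$ has measure $O(e^{-b}\ell_b^6)$. All three claims follow, because $\sum_b\ell_b^{-94}$ is bounded. In the second claim the $b_i$ are bounded, and in the third $\ell_{b_2}$ is large.
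\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
On good points the density of $\bar\mu$ is $O(N)$ with probability close to one. So part (iii) follows from Lemmas~\ref{lem:trunc} and~\ref{lem:multi}.

We now bound $\mu_\beta(I)$ from below. Let $s$ be large, and put $Z_k^*=1+\sum_{s<j\le k}(\alpha-Y_j(\theta))$. Consider the paths satisfying
\[
|Y_j|\le\ell_j^2,\qquad Z_k^*\ge100\log^+(\ell_k/2s),\qquad Z_{n-s}^*\in[1,2].
\]
For the centred walk, the event that $Z^*\ge0$ throughout and $Z^*_{n-s}\in[1,2]$ has probability $\asymp n^{-3/2}$. By \eqref{eq:ballot}, a violation of the other constraints costs a factor
\[
\ll\sum_{i\ge s}i^{-3/2}\log^3i+\sum_{\ell\ge s}e^{-\ell},
\]
which is small. So, by \eqref{eq:tilt}, the union $\mathcal U(\theta)$ of the cells that meet these paths has $\gamma$-measure $p\gg e^{2s-n}$.

Let $I'$ be the middle third of $I$, and let $\mathcal N$ be the measure of the set of $\theta\in I'$ for which $\mathcal U(\theta)$ occurs. Lemma~\ref{lem:cell} gives $\E\mathcal N=(1+O(1/s))|I'|p$. It also gives the probability $(1+O(1/s))p^2$ for pairs with $b_2=s$, in the notation of the previous proof. For the other pairs use the first bound in \eqref{eq:pi}, now with $z_b=100\log^+(\ell_b/2s)-1$ and bounded $y$. They contribute
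\[
\ll p\sum_be^{-b}\ell_b^6\,e^{b+s-n}(s/\ell_b)^{100}\ll ps^7e^{s-n}\ll p^2/s .
\]
Hence $\mathcal N\ge|I'|p/2$ with probability $1-O(1/s)$.

Let $\phi$ be the Fej\'er kernel of degree $\lfloor e^{n-s}\rfloor$. Up to $O(1)$, the difference $\phi*X(\theta)-\sum_{s<j\le n-s}Y_j(\theta)$ is a linear form with $\mathfrak s\ll s^3$ for the weights of these cells. By Lemma~\ref{lem:mom}, the points of $I'$ at which $\mathcal U(\theta)$ occurs and this difference exceeds $s^4$ in absolute value have expected measure $O(p/s)$. So, with probability $1-O(1/s)$, some $\theta\in I'$ satisfies $\phi*X(\theta)\ge m_n-2s^4$. By \eqref{eq:Jensen}, this implies $\mu_\beta(I)\gg_s1$.

Since $e^{\cM}\ge\mu_4(I)/\mu_3(I)$, part (i) is proved. Finally, by (i) and (iii), we have $\mu_\beta(I^\eta)\le2\mu_\beta(I)$ with probability close to one when $\eta$ is small. So (ii) follows from \eqref{eq:maxbeta}.
\end{proof}

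\section{Proof of Proposition \ref{prop:Laplace}}\label{sec:Laplace}

We use three further parameters: a window radius $R$, a low cutoff $r$ and a high cutoff $d$, where $r$ and $d$ are much larger than $s$. Put $n'=\lfloor n/2\rfloor$. We call $(\xi_k)_{k\le e^r}$ the \emph{coarse variables}. The \emph{local data} at $\theta$ are
\[
\cT(\theta)=\Big((Y_j(\theta))_{n-d<j\le n-s},\ \big(X^\circ(\theta+u/N)-W_{n-d}(\theta)\big)_{|u|\le R}\Big)\in\R^{d-s}\times L^1[-R,R].
\]
Let $J=(J_j)_{n'<j\le n-d}$ be grid intervals, and let $F_J$ be the weight of the corresponding cell at the point $\pi/2$, which we may assume lies in the enlarged interval. For a bounded function $\Phi$ of the local data, put
\[
\tau(\Phi,J)=\frac{\E[F_J\,\Phi(\cT(\pi/2))]}{\G F_J}.
\]

\begin{lem}\label{lem:decor}
Fix $m,\delta,s,R$, then large $r$ and $d$, and then a polynomial $F_0\ge0$ in the coarse variables. Let $\theta_1,\dots,\theta_m\in I$ be at mutual distances at least $\delta$. Let $\cC$ be a cell that uses all pairs $(j,\theta_i)$ with $r<j\le n-d$, and let $J^i$ be its intervals at $\theta_i$ with $j>n'$. With $F=F_0F_\cC$,
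\begin{equation}\label{eq:decor}
\E\Big[F\prod_i\Phi_i(\cT(\theta_i))\Big]=\G F\cdot\Big(\prod_i\tau(\Phi_i,J^i)+o(1)\Big).
\end{equation}
This holds uniformly in the points, in the cell, and in functions $\Phi_i$ whose supremum norms and Lipschitz constants are bounded.
\end{lem}

\begin{proof}
Write $\E_F$ for $\E[F\,\cdot\,]/\G F$. Everything in Steps 1 and 2 applies equally to $F_J$. A \emph{local statistic} at $\theta$ is a sum
\[
T=-\sum_k\varphi(k/N)\,\frac{p_ke^{\pm\ii k\theta}}k ,
\]
where $\varphi$ is a fixed function of Gevrey class $2$ with compact support in $(0,\infty)$.

\emph{Step 1: moments of local statistics.} Let $f_K$ be the convolution of the Fej\'er kernel of degree $K$ with $(1+K|x|)^{-2}$. Then $f_K\gg(1+K|x|)^{-2}$ on $[-\pi,\pi]$, and the Fourier coefficients of $f_K$ are $O(1/K)$. The statistic $T$ is the sum, over the eigenangles $\vartheta$, of a kernel that is $O((1+N|\theta-\vartheta|)^{-2})$. So for $K\le N$,
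\[
|T|\ll\sum_\vartheta f_K(\theta-\vartheta)\ll\frac gK+\Big|\sum_{k\le K}O(1/K)\,p_k\Big| .
\]
Take $K=\lfloor g/(8l)\rfloor$ and apply Lemma~\ref{lem:mom} with $\lambda=1$ and $\mathfrak s\ll\log^3(2l)$. For each fixed $l$ this gives
\begin{equation}\label{eq:Tmom}
\limsup\E_F|T|^{2l}\le(Cl)^{2l},
\end{equation}
with $C$ independent of $l$.

\emph{Step 2: reduction to polynomials.} We show that $\cT(\theta)$ can be approximated, arbitrarily well in $L^1(\E_F)$, by a linear function of finitely many local statistics. Let $\varphi_0$ be a Gevrey function equal to $1$ on $[0,1]$ and to $0$ beyond $2$.

First consider the part of $X^\circ$ with multiplier $1-\varphi_0(k/UN)$, where $U$ is large. Up to $O(1/N)$ it equals $\sum_\vartheta\mathfrak k(\theta-\vartheta)$. A dyadic decomposition shows that $\|\mathfrak k\|_{L^1}\ll1/(UN)$. The norm of this part in $L^1[-R,R]$ is $\ll N\sum_\vartheta(f_K*|\mathfrak k|)(\theta-\vartheta)+o(1)$, where $K=\lfloor g/(8R)\rfloor$. As in Step 1, this has $\E_F$-mean $O(1/U)$.

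What remains of the data has multipliers $\varphi_0(t/U)e^{\ii ut}-\1_{t\le e^{-d}}$ and $\1_{e^{j-n-1}<t\le e^{j-n}}$, where $t=k/N$. These are $O(t)$ near $0$, and they are Gevrey apart from finitely many jumps in $(0,e^{-s}]$. Cut them off near $0$ and smooth the jumps. This changes the data by linear forms with arbitrarily small $\mathfrak s$, to which Lemma~\ref{lem:mom} applies. Finally, the derivative in $u$ is again a combination of local statistics. By Step 1 we may therefore restrict $u$ to a finite grid.

So we may assume that each $\Phi_i$ is a bounded Lipschitz function of a vector $\mathbf T$ of local statistics. By the Arzel\`a--Ascoli theorem, it suffices to treat finitely many such functions. For any $c,\e>0$, Bernstein's weighted approximation theorem \cite{Lub} provides a polynomial $P_i$ with $|\Phi_i-P_i|\le\e e^{c|\mathbf T|}$. Since $P_i$ grows polynomially, we even have $|\Phi_i-P_i|\le2\e\sum_{l\le l_0}(c|\mathbf T|)^l/l!$ for some $l_0$. If $c$ is small, \eqref{eq:Tmom} shows that replacing the $\Phi_i$ by the $P_i$ changes both sides of \eqref{eq:decor} by $O(\e)\G F$.

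It is thus enough to prove the following. Let $T_1,\dots,T_M$ be local statistics, and let group $i$ consist of those attached to $\theta_i$. Then
\begin{equation}\label{eq:poly}
\E_F\prod_aT_a=\prod_i\tau_i^0+o(1),
\end{equation}
where $\tau_i^0$ is bounded and depends only on $g$, on $J^i$, and on the functions and signs in group $i$. We also need the same formula for $F_J$, which is proved in the same way and identifies $\tau_i^0$ with $\tau$.

\emph{Step 3: the ratios formula.} By \eqref{eq:pk}, $\|F\prod T_a\|_*\le e^{O(g)}$. Also $\G F\ge e^{-n^C}$. So by \eqref{eq:long} we may replace $\E[F\prod T_a]$ by $\int AF\prod T_a\rd\Theta$. \emph{This is the only use of Theorem~\ref{thm:hom}.}

Write $\varphi_a(t)/t=\int\omega_a(v)e^{-(a+\ii v)t}\rd v$, where $\omega_a(v)\ll e^{-c\sqrt{|v|}}$. Then
\[
T_a=\int\omega_a(v_a)\oint_{|\zeta_a|=1/4}\frac{L(z_a)}{L(w_a)}\,\frac{\mathrm d\zeta_a}{2\pi\ii\zeta_a^2}\rd v_a,\qquad w_a=e^{\pm\ii\theta_i-(a+\ii v_a)/N},\quad z_a=w_ae^{\zeta_a/N}.
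\]
Apply Lemma~\ref{lem:ratio} with $Q=AF$. For each $\epsilon$ we must study
\begin{equation}\label{eq:term}
\prod_az_a^{g(1-\epsilon_a)}\ \mathcal R(x,w)\ \frac{\G[(AF)(\xi+\sigma)]}{\G F}.
\end{equation}
The first factor is $O(1)$. Because the moduli of the $z_a$ are distinct, every factor in the denominator of $\mathcal R$ is $\gg1/N$. Put $V=2+\max|v_a|$. If $V>\sqrt N$, then $\mathcal R\ll N^C$ and $\kappa_j(\sigma)\ll1$ for $j\le n$. By Lemma~\ref{lem:shift}, \eqref{eq:term} is then $\ll\exp(C\log^4V)$.

Suppose now that $V\le\sqrt N$. Each $x_a$ and each $w_a$ is within $O(V/N)$ of one of the points $e^{\pm\ii\theta_i}$. Give the $x_a$ charge $+1$ and the $w_a$ charge $-1$. If the total charge near $e^{\ii\theta_i}$ is $n_i$, then the total charge near $e^{-\ii\theta_i}$ is $-n_i$. The only factors of $\mathcal R$ that can be small pair a point near $e^{\ii\theta_i}$ with a point near $e^{-\ii\theta_i}$. Hence
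\begin{equation}\label{eq:charge}
\mathcal R\ll V^CN^{-\sum n_i^2}.
\end{equation}
Write each point of group $i$ as $e^{\pm\ii\theta_i+\zeta/N}$. By partial summation, the translation by $\sigma$ shifts $Y_j(\theta_i)$ by $\sigma_{j,i}+O(e^{-j})$, where
\[
\sigma_{j,i}=\frac12\sum_{k\in\text{block }j}\frac1k\sum_{\text{points of group }i}(\text{charge})\,e^{k\zeta/N}\ll\min(1,Ve^{j-n}).
\]
The covariance matrix of $(Y_j(\theta_i))_i$ is close to $\frac12\mathrm{Id}$. So $\kappa_j'\ll e^{-j}+\min(1,Ve^{j-n})$. Lemma~\ref{lem:shift} again bounds \eqref{eq:term} by $O(\exp(C\log^4V))$. This bound is integrable against $\prod\omega_a$. We may therefore restrict $v$ to a compact set.

\emph{Step 4: factorization.} By \eqref{eq:charge}, the terms in which some $n_i\ne0$ are now $O(1/N)$. Suppose that all $n_i$ vanish. The angles $\theta_i$ then cancel from $\prod z_a^{g(1-\epsilon_a)}$. The factors of $\mathcal R$ that are not small have product $1+O(1/N)$, since the exponents of each limiting value add up to zero. This is clear for pairs of points near two different locations. For pairs near one location, which carries $h$ charges of each sign, the sum is $h^2-\binom{h+1}2-\binom h2=0$. The remaining factors of $\mathcal R$ split according to the groups, and they do not involve the $\theta_i$.

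By Lemma~\ref{lem:shift} we may drop $A$, at the cost of $o(1)$. Since all $n_i$ vanish, $\sqrt k\,\sigma_k\ll k/N$. So the coarse block and the blocks $j\le n'$ are shifted by $O(N^{-1/2})$. By Lemma~\ref{lem:shift} and Cauchy's estimate, they contribute a factor $1+o(1)$.

For $j>n'$, the shift is $\sigma_{j,i}+O(N^{-1/2})$, and the covariance matrix is $\frac12\mathrm{Id}+O(N^{-1/2})$. In view of \eqref{eq:Ppm}, removing these errors changes the ratio in block $j$ by $O(N^{-1/2}n^C)$. Hence
\[
\frac{\G[(AF)(\xi+\sigma)]}{\G F}=\prod_i\prod_{n'<j\le n-d}\frac{\int P^+_{j,\theta_i}(y+\sigma_{j,i})\,\gamma(\mathrm dy)}{\int P^+_{j,\theta_i}(y)\,\gamma(\mathrm dy)}+o(1).
\]
So \eqref{eq:term} is, up to $o(1)$, a product over the groups. The factor of group $i$ depends only on $g$, on $J^i$, and on the variables $v_a,\zeta_a,\epsilon_a$ of that group. Summing over $\epsilon$ and integrating gives \eqref{eq:poly}.
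\end{proof}

We next define a local function that counts each cluster once. Fix $s,y,R$. For $\theta\in I$ and $x\in\R$, put
\[
\Xi(u)=\min\big(X^\circ(\theta+u/N)+x-m_n,\ y\big).
\]
Split the constraints \eqref{eq:good} into three sets, according to whether their index lies in $[s,r]$, in $(r,n']$ or in $(n',n-s]$. In the third set, replace $Z_k$ by $Z_k-x$. Let $\Gamma_i=(1-v_i)_+$, where $v_i\ge0$ is the largest amount by which a constraint in the $i$-th set is violated. With $\psi(t)=(1-e^{-t})/t$, define
\[
f_0(\theta,x)=\Gamma_1\Gamma_2\Gamma_3\cdot\frac12\int_{-1}^1e^{\beta\Xi(u)}\rd u,\qquad f(\theta,x)=f_0(\theta,x)\,\psi\Big(\int_{-R}^Re^{\beta\Xi(u)}\rd u\Big).
\]
Both functions are at most $e^{\beta y}$, and they vanish unless $\theta$ is nearly good.

Let $\Gamma_0=(1-(r^{1/3}-Z_r)_+)_+$. Define the truncated derivative martingale density
\[
D_r(\theta)=\Gamma_0\Gamma_1\,Z_r(\theta)\,e^{r-2Z_r(\theta)},
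\]
where $\alpha$ is replaced by its limit $1$. This is a bounded continuous function of the coarse variables, and it does not depend on $q,g,\beta$. By \eqref{eq:cov}, \eqref{eq:tilt} and \eqref{eq:ballot}, for points at mutual distances at least $\delta$,
\begin{equation}\label{eq:Dr}
\G\prod_{i\le m}D_r(\theta_i)\ll_{m,\delta,s,y}1\qquad\text{uniformly in }r .
\end{equation}

\begin{lem}\label{lem:int}
Fix $s,y,R,m,\delta,x_{\max}$ and $\e>0$. If $r$ is large enough, there are numbers $c=c(q,g)\ge0$, bounded in terms of $s,y,\beta$ only, with the following property. Let $k\le m$, let $\theta_1,\dots,\theta_k\in I$ be at mutual distances at least $\delta$, and let $|x_i|\le x_{\max}$. Let $\Psi$ be a fixed continuous compactly supported function of the coarse variables, with values in $[0,1]$. Then, uniformly in the $\theta_i$ and $x_i$,
\[
\Big|N^k\,\E\Big[\Psi\prod_if(\theta_i,x_i)\Big]-\G\Big[\Psi\prod_ic\,e^{2x_i}D_r(\theta_i)\Big]\Big|\le\e+o(1).
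\]
\end{lem}

\begin{proof}
Implied constants may depend on the fixed parameters, but not on $r$ or $d$. As in Lemma~\ref{lem:multi}, the cells on which all $k$ points are nearly good have total measure $O(N^{-k})$. In this bound the constraints in a bounded number of initial and final blocks are omitted. By \eqref{eq:ballot}, the cells on which also $Z_r(\theta_i)\le r^{1/3}$ have total measure $O(r^{-1/2}N^{-k})$. So we may insert the factors $\Gamma_0$.

\emph{Step 1: decomposition into cells.} Cover the support of $\Psi$ by small cubes, and decompose according to the cells $\cC$ in the blocks $r<j\le n-d$. On each cube and cell, freeze the coarse variables and these $Y_j(\theta_i)$ at representative values. The function $f$ is Lipschitz with respect to the supremum norm of the path. So the total error is $O(1/r+1/d)$ if the cubes are small enough.

After freezing, $f(\theta_i,x_i)$ has the form $\Gamma_1\Gamma_2\,\Phi_{w_i,J^i}(\cT(\theta_i))$, where $w_i=Z_{n'}(\theta_i)-x_i$. The functions $\Phi_{w,J}$ are uniformly bounded and Lipschitz, also in $w$. They vanish unless the blocks $n-d<j\le n-s$ complete a nearly good path.

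Next replace the indicator of the cube and cell by its weight $F_0F_\cC$. To bound the error, multiply each $F_\cC^{j,\theta}$ by the weights of the cells in the blocks $n-d<j\le n-s_1$, where $s_1=\max(s,s_0(m))$. By Lemma~\ref{lem:cell}, the total error is again $O(1/r+1/d)$.

Now apply Lemma~\ref{lem:decor}. Its errors add up to $o(1)$, because the cells that contribute have total measure $O_d(N^{-k})$. The sum over cells then factors over the points. Put
\[
H(w)=\sum_J\gamma(J)\,\tau(\Phi_{w,J},J),\qquad\widetilde H(w)=Ne^{-\alpha^2n'+2\alpha w}H(w).
\]
By Lemma~\ref{lem:cell}, $\tau(\Phi_{w,J},J)$ is at most a constant times the $\gamma$-measure of the nearly good completions. So \eqref{eq:tilt} and \eqref{eq:ballot} give
\begin{equation}\label{eq:H}
0\le\widetilde H(w)\ll_{s,y}1+|w|,\qquad|\widetilde H(w)-\widetilde H(w')|\ll(1+|w|)\,|w-w'|\quad\text{if }|w-w'|\le1 .
\end{equation}
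The second bound lets us unfreeze the blocks $r<j\le n'$ at a cost $O(1/r)$. Using \eqref{eq:tilt} on these blocks, we arrive at
\begin{equation}\label{eq:afterdecor}
N^k\E\Big[\Psi\prod_if\Big]=\G\Big[\Psi\prod_i\Gamma_0\Gamma_1e^{\alpha^2r-2\alpha(Z_r(\theta_i)-x_i)}\,h(Z_r(\theta_i),x_i)\Big]+O\big(r^{-1/2}+d^{-1}\big)+o(1).
\end{equation}
Here $h(z,x)=\mathbf E_z[\Gamma_2\widetilde H(Z_{n'}-x)]$, and under $\mathbf E_z$ the depth is a centred walk started from $Z_r=z$. Only $z\in[r^{1/3}-1,Cr^3]$ occurs.

\emph{Step 2: evaluation of $h$.} Embed the walk in a Brownian motion of variance $1/2$ per unit time. We replace $\Gamma_2$ by the indicator that this motion stays positive on $[r,n']$. Both functions vanish unless the walk stays above $-O(1)$. Both equal $1$ unless, for some $l\in(r,n']$, either $Z_l\le200\log l$ or the motion oscillates by more than $100\log l$ on $[l-1,l]$.

By \eqref{eq:H} and \eqref{eq:ballot}, the large oscillations contribute $\ll\sum_{l>r}(z+l)e^{-c'\log^2l}$, with $c'>0$. The event $Z_l\le200\log l$ contributes $O(e^{-c'\sqrt z})$ if $l-r\le z^{3/2}$, and $O(z(l-r)^{-3/2}\log^3l)$ otherwise. The total error is $O(\sqrt z)$.

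With $t=n'-r$, the density at $w>0$ of the killed motion is $(\pi t)^{-1/2}(e^{-(w-z)^2/t}-e^{-(w+z)^2/t})$. Let $n\to\infty$ with $r,z,x$ bounded. By \eqref{eq:H},
\[
h(z,x)=z\big(c+O(r^{-1/6})+o(1)\big),\qquad c=\frac4{\sqrt\pi\,n'^{3/2}}\int_0^\infty\widetilde H(w)\,we^{-w^2/n'}\rd w\ll_{s,y}1 .
\]
The number $c$ does not depend on $z$, $x$ or $\theta$. Insert this into \eqref{eq:afterdecor}, use \eqref{eq:Dr} and $\alpha\to1$, and take $r$ and $d$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Laplace}]
We prove the statement with $O(\e)$ in place of $\e$. The parameters will be chosen in the following order: $s,y$; then $\Lambda_1$; then $m$ and $x_0$; then $R$ and the partition; then $\delta$; and finally $r$. Each can be chosen to serve all the given values of $\beta$. Put
\[
\cD_b=\int_{B_b}e^{2\bar X}D_r\rd\theta,\qquad x(\theta)=\bar X(\theta)+\beta^{-1}\log\lambda_b\quad(\theta\in B_b).
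\]
Let $B_b'$ be $B_b$ with a piece of length $\delta$ removed at each end. Define $\nu(\mathrm d\theta)=Nf_0(\theta,x(\theta))\rd\theta$ and
\[
t_b=\nu(B_b'),\qquad\mathcal N_b=N\int_{B_b'}f(\theta,x(\theta))\rd\theta,\qquad\mathcal I_b=c\int_{B_b'}e^{2x}D_r\rd\theta .
\]
Let $P_b$ be the $\nu^{\times2}$-measure of the pairs in $B_b'$ at distance greater than $(R-1)/N$. By Lemma~\ref{lem:multi}, the moments of $\nu(I)$ are bounded in terms of $s,y,\Lambda$. By the same lemma, $\E\sum_bP_b$ is as small as we like when $R$ is large and the partition is fine.

\emph{Step 1: one cluster in each interval.} Let $\theta\in B_b'$. Up to a factor $1+o(1)$, the argument of $\psi$ in $f(\theta,x(\theta))$ is at least the $\nu$-mass within distance $(R-1)/N$ of $\theta$. Since $\psi$ is decreasing and $1$-Lipschitz,
\begin{equation}\label{eq:Nb}
\mathcal N_b\le1-e^{-t_b}+P_b+o(1)t_b .
\end{equation}
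Let $\mathfrak b$ be $\Lambda$ times the $\bar\mu$-mass of the points that lie outside $\bigcup B_b'$ or have $\Gamma_1\Gamma_2\Gamma_3<1$. On the event that the truncation in $\Xi$ is inactive, the argument of $\psi$ is at most $(1+o(1))(t_b+\mathfrak b)$. This gives
\[
\mathcal N_b\ge1-e^{-t_b}-O(t_b\mathfrak b)-o(1)t_b .
\]
By Lemma~\ref{lem:trunc} and Proposition~\ref{prop:loc}, we can choose $s,y$ so that, for all small $\delta$, the truncation is inactive and $\mathfrak b(1+\bar\mu(I))$ is small, with probability close to one. Put $\bar{\mathcal N}_b=\min(\mathcal N_b,1)$. We conclude that
\begin{equation}\label{eq:prod}
\E\Big|\exp\Big(-\sum_b\lambda_b\mu_\beta(B_b)\Big)-\prod_b(1-\bar{\mathcal N}_b)\Big|\le\e+o(1).
\end{equation}

\emph{Step 2: the intensities are small.} Passing to a subsequence, we may assume that $c$ converges. By \eqref{eq:Dr}, there is $\Lambda_1=\Lambda_1(s,y,\Lambda,\e)\ge1$ such that $\G(\sum\mathcal I_b>\Lambda_1)\le\e$. Choose $x_0$ with $3e^{-2x_0}\le\e/(\Lambda\Lambda_1)$. Use a prime to denote the quantities defined with $x+x_0$ in place of $x$, so that $\mathcal I_b'=e^{2x_0}\mathcal I_b$.

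Let $\Psi_b$ be a continuous function with $\1\{\mathcal I_b'\ge3\}\le\Psi_b\le\1\{\mathcal I_b'\ge2\}$, multiplied by a cutoff to a large compact set. By Lemma~\ref{lem:int} with $k=0,1$ and by \eqref{eq:Nb},
\[
\G\Psi_b\le\G[\Psi_b(\mathcal I_b'-1)]\le\E P_b'+\e|B_b|+o(1).
\]
Summing over $b$ shows that $\max_b\mathcal I_b\le\e/(\Lambda\Lambda_1)$ with probability $1-O(\e)$. By \eqref{eq:Dr} and the bound on $c$, the removed pieces contribute an amount with small mean when $\delta$ is small. Since $\mathcal I_b=c\lambda_b^{2/\beta}\int_{B_b'}e^{2\bar X}D_r$, we get the claim on $\max_b\cD_b$, with $c_\beta=c$. We also get
\begin{equation}\label{eq:gaps}
\G\Big|\sum_b\mathcal I_b-c\sum_b\lambda_b^{2/\beta}\cD_b\Big|\le\e .
\end{equation}

\emph{Step 3: inclusion--exclusion.} Choose $m$ with $(2\Lambda_1)^m/m!\le\e$. Let $\Psi$ be a continuous compactly supported function of the coarse variables, with values in $[0,1]$ and $\G\Psi\ge1-O(\e)$, such that $\sum\mathcal I_b\le2\Lambda_1$ and $\max\mathcal I_b\le2\e/\Lambda_1$ on its support.

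Write $e_k$ for the elementary symmetric polynomials. By the Cauchy--Schwarz inequality,
\[
\E|e_k(\mathcal N)-e_k(\bar{\mathcal N})|\le\Big(\E\sum_b(\mathcal N_b-1)_+\Big)^{1/2}\big(\E\,\nu(I)^{2k-1}\big)^{1/2}.
\]
By \eqref{eq:Nb}, this is at most $\e/m$ for all $k\le m$, provided $R$ is large and the partition is fine. Points in different intervals $B_b'$ are at distance at least $\delta$. So Lemma~\ref{lem:int} gives, for large $r$,
\[
\E[\Psi e_k(\bar{\mathcal N})]=\G[\Psi e_k(\mathcal I)]+O(\e/m)+o(1)\qquad(k\le m).
\]
On the support of $\Psi$ we have $e_m(\mathcal I)\le\e$. Bonferroni's inequalities, applied to both $\bar{\mathcal N}$ and $\mathcal I$, now give
\[
\E\Big[\Psi\prod_b(1-\bar{\mathcal N}_b)\Big]=\G\Big[\Psi\prod_b(1-\mathcal I_b)\Big]+O(\e)+o(1)=\G\exp\Big(-\sum_b\mathcal I_b\Big)+O(\e)+o(1).
\]
In the last step we used $\sum\mathcal I_b^2\le4\e$ on the support of $\Psi$. Finally $\E\Psi=\G\Psi+o(1)$, so $\Psi$ may be removed on the left at a cost $O(\e)$. Together with \eqref{eq:prod} and \eqref{eq:gaps}, this proves \eqref{eq:Laplace}.
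\end{proof}

\end{document}
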